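# Torsion and Parity on affine Grassmannians in bad Characteristic

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

In this paper we prove that the torsion conjecture of Mirković and Vilonen [MV1, 6.3] holds at all primes up to a constant. Let $G$ be a connected complex reductive group. The conjecture asserts that the standard sheaves $\mathcal I^!_\lambda(\mathbb Z)$ on the affine Grassmannian of $G$, which realize the Weyl modules of the dual group, have torsion-free stalks. We show that a single positive integer, depending only on $G$, kills the torsion in all stalks of all these sheaves (Theorem 6.2). The reason is a statement over fields: in every characteristic, a tilting sheaf whose highest weight is far enough from the walls is a parity sheaf (Theorem 6.3).

At good primes the situation is understood. There are no torsion classes and all tilting sheaves are parity sheaves, by the work of Juteau, Mautner and Williamson [JMW2], Achar and Rider [ARd], and Mautner and Riche [MR]. At bad primes both statements are false. Juteau [J] found torsion in the stalks, and parity sheaves need not be perverse [JMW2], although their perverse cohomology sheaves are always tilting [BGMRR]. Our theorems bound both failures uniformly in the highest weight.

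The main new ingredient is algebraic. Every finitely generated commutative algebra with an action of a reductive group acquires a good filtration when it is tensored with a large Steinberg module (Theorem 5.1). For a finite dimensional module this is elementary, see [A]. For algebras we use the finite generation theorem of Touzé and van der Kallen [TK], together with van der Kallen's method of Grosshans hulls [vdK]. The Steinberg module then plays the role which the regular representation has in the transfer argument for finite groups.

In sections 2 and 3 we express the integral costalks in terms of the dual group, starting from the characteristic zero results of [ABG] and [GR]. In §4 we prove a vanishing theorem for the cotangent bundle of the flag variety, which in good characteristic is due to Kumar, Lauritzen and Thomsen [KLT]. Section 5 treats Steinberg modules, and §6 contains the main theorems. The method does not give explicit values for the constants.

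## 2. The Wakimoto Functor

Each component of the affine Grassmannian $\mathcal G$ is, as a stratified space, a component of the affine Grassmannian of the adjoint group. We therefore assume that $G$ is adjoint. Let $T\subset G$ be a maximal torus and let $\check G\supset\check T$ be the dual group over $\mathbb Z$; it is simply connected. Roots and weights are those of $\check G$. We write $N$ for the number of positive roots, $Q_+$ for the monoid they generate, and $\check B$ for the Borel subgroup of the negative roots. A *lattice* is a module which is free of finite rank over $\mathbb Z$.

For dominant $\lambda$ put $\nabla(\lambda)=\operatorname{Ind}_{\check B}^{\check G}\mathbb Z_\lambda$ and $d_\lambda=\dim\mathcal G_\lambda$. Let $V\mapsto\mathcal A_V$ be the geometric Satake equivalence. Then $\mathcal A_{\nabla(\lambda)}=\mathcal I^*_\lambda(\mathbb Z)$, and this sheaf is Verdier dual to $\mathcal I^!_\lambda(\mathbb Z)$ [MV2]. We denote by $i_\mu$ the inclusion of the point $t^\mu\in\mathcal G$, and by $\delta$ the skyscraper sheaf at $t^0$.

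Let $I$ be an Iwahori subgroup and $\mathcal Fl$ the affine flag variety. Let $j_{w!}$ and $j_{w*}$ be the standard and costandard perverse sheaves on $\mathcal Fl$. We recall two facts from [AB]; with integer coefficients they are proved in [AR, Chapters 3 and 4].

First, there are the Wakimoto sheaves $J_\mu$. They satisfy $J_\mu*J_\nu\cong J_{\mu+\nu}$, and $J_\mu=j_{t^\mu*}$ for dominant $\mu$. Let $\alpha$ be a simple root, with reflection $s$ and fundamental weight $\omega$. Our normalization is such that $t^\omega=xs$ with $x<xs$, and the Bernstein relation gives
$$J_\omega\cong j_{x*}*j_{s*},\qquad J_{\omega-\alpha}\cong j_{s!}*j_{x*}.\tag{2.1}$$

Secondly, there is Gaitsgory's exact central functor $Z$, with $Z(V)*\delta=\mathcal A_V$. The sheaf $Z(V)$ has a canonical filtration with subquotients $J_\mu\otimes V_\mu$, and passing to the associated graded is compatible with tensor products.

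**Proposition 2.2.** *There is an exact functor $F$ from finitely generated $\check B$-modules to $\operatorname P_I(\mathcal Fl,\mathbb Z)$, monoidal on lattices, such that $F(\mathbb Z_\mu)=J_\mu$ and $F(V)=Z(V)$ for $\check G$-modules $V$.*

This is the construction of [AB, §3]; let us check that it works over $\mathbb Z$. Consider the full subcategory $\mathcal C$ of finite sums of modules $V\otimes\mathbb Z_\mu$, with $V$ a $\check G$-lattice, and put $F(V\otimes\mathbb Z_\mu)=Z(V)*J_\mu$. A $\check B$-map $V\otimes\mathbb Z_\mu\to V'\otimes\mathbb Z_{\mu+\eta}$ is zero unless $\eta$ is dominant, and then it is the same as a $\check G$-map $V\to V'\otimes\nabla(\eta)$. We define $F$ on it by means of the top quotient $Z(\nabla(\eta))\to J_\eta$.

The identities which make $F$ a monoidal functor on $\mathcal C$ are equalities between morphisms of torsion-free perverse sheaves, so they follow from the case of characteristic zero. The associated graded of $F(\varphi)$ is $\varphi$. Hence $F$ preserves every exact sequence $M'\to M\to M''$ in $\mathcal C$. Since every finitely generated $\check B$-module is a quotient of an object of $\mathcal C$, the functor extends by cokernels to an exact functor [KS, §8.7]. The monoidal structure extends to lattices in the same way.

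We now define
$$\Phi^n(M)=\operatorname H^n\big(i_0^!(F(M)*\delta)\big),\qquad \Phi_I^n(M)=\operatorname{Hom}_I\big(\delta,F(M)*\delta[n]\big).$$
These are cohomological functors which vanish for $n<-N$. We extend them to all $\check B$-modules by filtered colimits. Convolution gives products $\Phi_I(M)\otimes\Phi_I(M')\to\Phi_I(M\otimes M')$ and $\Phi(M)\otimes\Phi_I(M')\to\Phi(M\otimes M')$ for flat $M,M'$.

For dominant $\mu$ the sheaf $J_\mu$ is a direct image from an affine space of dimension $d_\mu$. Base change therefore gives
$$\Phi^n(\mathbb Z_\mu\otimes V)=\operatorname H^{n+d_\mu}(i_{-\mu}^!\mathcal A_V).\tag{2.3}$$
Thus $\Phi$ records all costalks of all spherical perverse sheaves.

Put $\mathcal S=\Phi(\mathbb Z[\check B])$ and $\mathcal S_I=\Phi_I(\mathbb Z[\check B])$. The second action of $\check B$ on $\mathbb Z[\check B]$ makes $\mathcal S_I$ a graded $\check B$-algebra and $\mathcal S$ an equivariant module over it. Applying $\Phi$ to the cobar resolution of a flat module $M$ we obtain a convergent spectral sequence
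$$\operatorname H^i(\check B,M\otimes\mathcal S^j)\Longrightarrow\Phi^{i+j}(M).\tag{2.4}$$
There is a similar sequence for $\Phi_I$, and for any other cohomological functor which is bounded below and commutes with filtered colimits.

**Lemma 2.5.** *The weights of $\mathcal S^n$ and $\mathcal S_I^n$ lie in $Q_+$, and the weight spaces are finitely generated. The parts of weight zero of $\mathcal S$ and $\mathcal S_I$ are $\mathbb Z$ and $\operatorname H_T^*(\mathrm{pt})$.*

To see this, write $\Phi_I(\mathbb Z_\mu)=\operatorname{Hom}^*_I(J_\eta*\delta,J_{\eta+\mu}*\delta)$ with $\eta$ and $\eta+\mu$ dominant. Both sheaves are shifted costandard sheaves, so by the closure relations this group vanishes unless $-\mu\in Q_+$. The same then holds for $\Phi(\mathbb Z_\mu)$. The part of weight $\beta$ of $\mathcal S$ is $\Phi(\operatorname{Ind}_{\check T}^{\check B}\mathbb Z_{-\beta})$, and likewise for $\mathcal S_I$. The induced module has weights in $-\beta+Q_+$, each of finite multiplicity, and $-\beta$ occurs once. The lemma follows.

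With complex coefficients, the algebra $\bigoplus_{\mu\text{ dominant}}\Phi_I(\mathbb Z_\mu\otimes\mathbb Z[\check G])$ is the multihomogeneous coordinate ring of the Grothendieck–Springer variety. See [ABG, Theorem 8.5.2], and [GR, §8] for this equivariant form. Taking the fiber at the base point of the flag variety, we get isomorphisms of graded $\check B$-algebras
$$\mathcal S_I\otimes\mathbb C\cong\operatorname{Sym}(\check{\mathfrak g}/\check{\mathfrak u})_{\mathbb C},\qquad \mathcal S\otimes\mathbb C\cong\operatorname{Sym}(\check{\mathfrak g}/\check{\mathfrak b})_{\mathbb C}.\tag{2.6}$$
Here $\check{\mathfrak u}$ is the nilradical of $\check{\mathfrak b}$, and the generators have degree 2. The subspace $\check{\mathfrak t}_{\mathbb C}$ corresponds to $\operatorname H^2_T(\mathrm{pt},\mathbb C)$, with the coroots of $\check G$ going to the roots of $G$.

## 3. The Algebra of Costalks

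**Theorem 3.1.** *As a graded $\check B$-module over $\mathbb Z$ we have $\mathcal S\cong\operatorname{Sym}(\check{\mathfrak g}/\check{\mathfrak b})$.*

We will show that the first discrepancy between the two sides would be invariant under the Weyl group $W$, which Lemma 2.5 forbids. The invariance comes from the following lemma. Fix a simple root $\alpha$ and let $\check P\supset\check B$ be the corresponding minimal parabolic subgroup.

**Lemma 3.2.** *There is a map of $\check B$-modules $y:\mathbb Z_\alpha\otimes\mathcal S^n\to\mathcal S^{n+2}$, commuting with the action of $\mathcal S_I$, and there are exact sequences*
$$0\to\mathcal S^n/y\mathcal S^{n-2}\to K^n\to\ker\big(y\,|\,\mathbb Z_\alpha\otimes\mathcal S^{n-1}\big)\to0$$
*in which $K^n$ is the restriction of a $\check P$-module.*

We work in the non-equivariant derived category of $\mathcal Fl$ and use the notation of (2.1). The restriction of $J_\omega=j_{xs*}$ to the cell of $x$ is a shift of the constant complex $\operatorname H^*(\mathbb C^*)$. Projection to $\operatorname H^0$ defines a morphism $a:J_\omega\to j_{x*}[1]$. It becomes an isomorphism after direct image to the partial affine flag variety attached to $s$. Dually, there is a morphism $\epsilon:j_{e*}\to j_{s!}[1]$ which is an isomorphism on global cohomology. Let $C$ be the cone of the composition
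$$J_\omega\xrightarrow{\ a\ }j_{x*}[1]\xrightarrow{\ \epsilon*j_{x*}\ }J_{\omega-\alpha}[2],$$
and put $\Psi^n(M)=\operatorname H^n\big(i_0^!(C*F(M)*\delta)\big)$. For $M=\mathbb Z[\check B]$ we obtain the map $y$, together with a long exact sequence
$$\cdots\to\mathbb Z_\omega\otimes\mathcal S^n\to\mathbb Z_{\omega-\alpha}\otimes\mathcal S^{n+2}\to\mathcal T^n\to\cdots,\qquad \mathcal T=\Psi(\mathbb Z[\check B]).$$
The map $y$ commutes with $\mathcal S_I$ because the two act on different factors of a convolution. The sequences of the lemma hold with $K^n=\mathbb Z_{\alpha-\omega}\otimes\mathcal T^{n-2}$.

We claim that $\Psi$ vanishes on $\check P$-lattices. First let $M=\mathbb Z_\nu\otimes V$, where $V$ is a $\check G$-lattice and $\nu$ is a dominant character of $\check P$. The orbit $I\cdot t^\nu\subset\mathcal G$ is stable under the parahoric subgroup of $s$. So $F(M)*\delta$ is equivariant for this subgroup, and its convolution with $\operatorname{Cone}(a)$ is zero. Further, for any $I$-equivariant complex $\mathcal B$, the costalk at $t^0$ of $\operatorname{Cone}(\epsilon)*\mathcal B$ is the cohomology of $\mathbb P^1$ with coefficients in the tensor product of $\operatorname{Cone}(\epsilon)$ and a complex with constant cohomology sheaves. This is zero as well. Hence $\Psi(M)=0$.

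By ampleness on $\check G/\check P$, an arbitrary $\check P$-lattice embeds in a module of the above form, with a lattice as quotient. As $\Psi$ is uniformly bounded below, the claim follows by dimension shifting.

In particular $\Psi(\mathbb Z[\check P])=0$. The analogue of (2.4) for this module has the terms $R^i\operatorname{Ind}_{\check B}^{\check P}\mathcal T^j$. They lie in the two columns $i=0,1$, so they all vanish. A quasi-coherent sheaf $\mathcal E$ on $\mathbb P^1_{\mathbb Z}$ without cohomology satisfies $\mathcal E(1)\cong\Gamma(\mathcal E(1))\otimes\mathcal O$. Therefore $\mathbb Z_\omega\otimes\mathcal T^j$ is a $\check P$-module. Since $\alpha-2\omega$ is a character of $\check P$, so is $K^n$. This proves the lemma.

Let us turn to the theorem. Set $y_\alpha=y(1)\in\mathcal S^2$. By (2.6), the map $y$ on $\mathcal S\otimes\mathbb C$ is multiplication by $y_\alpha$. This element is nonzero there, for otherwise $K^1\otimes\mathbb C=\mathbb C_\alpha$ would be a $\check P$-module. Thus $y$ is injective over $\mathbb C$, and Lemma 3.2 gives:
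$$\text{if }\mathcal S^{n-1}\text{ is torsion-free, then }\mathcal S^n/y\mathcal S^{n-2}\text{ is a }\check P\text{-module.}\tag{3.3}$$
Recall also that restriction from $\check P$ to $\check B$ is fully faithful, so these $\check P$-structures are compatible with all $\check B$-maps.

We prove by induction on $n\ge-N$ that $\mathcal S^n=0$ for $n$ odd or negative, that $Y=\mathcal S^2$ is torsion-free, and that $\mathcal S^{2m}=\operatorname{Sym}^mY$.

If $n$ is odd or $n\le0$, then $\mathcal S^{n-2}=0$. By (3.3), applied to every $\alpha$, the set of weights of $\mathcal S^n$ is $W$-stable. It lies in $Q_+$, so it contains at most the weight $0$, and Lemma 2.5 gives the assertion.

If $n=2$, the weights of $Y/\mathbb Zy_\alpha$ form an $s$-stable subset of $Q_+$, which cannot contain $\alpha$. So $y_\alpha$ generates the weight space $Y_\alpha$, and $Y$ has the same torsion as $Y/\mathbb Zy_\alpha$. The weights of the torsion of $Y$ are therefore $W$-stable and nonzero, and so there is no torsion.

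Now let $n=2m\ge4$. Since $\mathcal S^0=\mathbb Z$ and $\mathcal S^1=0$, the spectral sequence of equivariant cohomology gives
$$0\to X^*(T)\to\mathcal S_I^2\to Y\to0.\tag{3.4}$$
Hence the torsion-free quotient of $\mathcal S^n$ contains $\operatorname{Sym}^mY$, with finite index by (2.6). For a weight $\beta$ put
$$e(\beta)=\big|\operatorname{tors}\mathcal S^n_\beta\big|\cdot\big[\mathcal S^n_\beta/\operatorname{tors}:(\operatorname{Sym}^mY)_\beta\big].$$
The subgroup $y\mathcal S^{n-2}$ maps isomorphically onto the direct summand $y_\alpha\operatorname{Sym}^{m-1}Y$ of $\operatorname{Sym}^mY$. So $e(\beta)$ does not change if we replace $\mathcal S^n$ by $\mathcal S^n/y\mathcal S^{n-2}$ and $Y$ by $Y/\mathbb Zy_\alpha$. Both of these are $\check P$-modules, whence $e(s\beta)=e(\beta)$. Thus $e$ is $W$-invariant. It equals $1$ outside $Q_+\setminus\{0\}$, hence everywhere. This completes the induction.

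It remains to identify the lattice $Y\subset(\check{\mathfrak g}/\check{\mathfrak b})_{\mathbb C}$. Let $e_\beta,f_\beta,h_\beta$ be Chevalley generators and write $y_\alpha=c_\alpha e_\alpha$. Lift $y_\alpha$ to the vector $\tilde y_\alpha$ of weight $\alpha$ in (3.4). By (2.6) we have $f_\alpha\tilde y_\alpha=-c_\alpha h_\alpha\in X^*(T)$.

By Lemma 2.5 the cohomology of $\check B$ with coefficients in $\mathbb Z_{-\alpha}\otimes\mathcal S_I$ is computed by the complex $f_\alpha:(\mathcal S_I)_\alpha\to(\mathcal S_I)_0$. As $\mathcal S_I$ is now known to be even,
$$\Phi_I^3(\mathbb Z_{-\alpha})=X^*(T)/\mathbb Zc_\alpha h_\alpha.$$
On the other hand, put $\mathcal N=j_{x*}*\delta$. By (2.1),
$$\Phi_I^n(\mathbb Z_{-\alpha})=\operatorname{Hom}_I(J_\omega*\delta,J_{\omega-\alpha}*\delta[n])=\operatorname{Hom}_I(j_{s*}*\mathcal N,\mathcal N[n-1]).$$
Up to a common shift, $\mathcal N$ and $j_{s*}*\mathcal N$ are the costandard sheaves of the adjacent orbits $I\cdot t^\omega$ and $I\cdot t^{s\omega}$. So the last group is $\operatorname H_T^{n-1}(\mathbb C^*)$, where $T$ acts through a root of $G$. Roots of the adjoint group $G$ are primitive in $X^*(T)$. Therefore $\Phi_I^3(\mathbb Z_{-\alpha})$ is torsion-free, and $c_\alpha=\pm1$.

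Finally, a positive root $\beta$ which is not simple has the form $s_\alpha\beta'$, with $\beta'\ne\alpha$ a positive root of smaller height. Since $Y/\mathbb Zy_\alpha$ is a $\check P$-stable lattice, $Y_{\beta'}=\mathbb Ze_{\beta'}$ implies $Y_\beta=\mathbb Ze_\beta$. Thus $Y=\check{\mathfrak g}/\check{\mathfrak b}$, and Theorem 3.1 is proved.

*Remark 3.5.* As $\mathcal S$ is flat over $\mathbb Z$, the spectral sequence (2.4) is valid for all $\check B$-modules $M$, in particular for modules over $\mathbb F_p$.

## 4. The Vanishing Theorem

In this section and the next, $\Bbbk$ is a field of characteristic $p>0$ and $H=\check G_\Bbbk$. The statements are insensitive to field extension, so in the proofs $\Bbbk$ is algebraically closed. We write $\operatorname{St}_r=\nabla((p^r-1)\rho)$ for the Steinberg modules; their standard properties can be found in [Ja]. Let $X$ be the flag variety of $H$.

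**Theorem 4.1.** *For every $p$, every dominant $\mu$ and every $i>0$ we have $\operatorname H^i(T^*X,\mathcal O(\mu))=0$.*

Fix $i>0$. The group $M_\mu=\operatorname H^i(T^*X,\mathcal O(\mu))$ is a finitely generated graded module over $\Bbbk[\mathfrak h^*]$, by means of the proper moment map. Let $h(\mu,n)$ be the dimension of its part of degree at most $n$. We will find a constant $c$ such that
$$p^{2N}h(\mu,n)\le h(p\mu,pn+c)\qquad\text{for all }\mu,n.\tag{4.2}$$

Let $\mathcal D$ be the sheaf of crystalline differential operators on the line bundle $L=\mathcal O((p-1)\rho)$. By [BMR, §2], which applies to any smooth variety, $\mathcal D$ is a locally free sheaf of rank $p^{2N}$ on the Frobenius twist $T^*X^{(1)}$. Its restriction to the zero section is $\mathcal End(\operatorname{Fr}_*L)$. A function of degree $j$ along the fibers of $T^*X^{(1)}$ is a central operator of order at most $pj$.

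By the theorem of Andersen and Haboush, $\operatorname{Fr}_*L=\operatorname{St}_1\otimes\mathcal O$. The module $\operatorname{St}_1$ is simple over $\mathfrak h$, so there are $p^{2N}$ global sections of $\mathcal D$ which act on it by a basis of $\operatorname{End}(\operatorname{St}_1)$. Let $c$ bound their orders. They define a map $\mathcal O^{\oplus p^{2N}}\to\mathcal D$ on $T^*X^{(1)}$, which is an isomorphism along the zero section. The zero section is the fiber of the moment map over $0$. By properness the map is an isomorphism over an open neighborhood of $0$ in $\mathfrak h^{*(1)}$. (This is a form of the familiar Azumaya property at the weight $-\rho$.)

Twisting by $\mathcal O(\mu)^{(1)}$ and taking cohomology, we get a map
$$\big(M_\mu^{(1)}\big)^{\oplus p^{2N}}\longrightarrow\operatorname H^i\big(X,\mathcal O(p\mu)\otimes\mathcal D\big)$$
which is an isomorphism near $0$. The associated primes of the source are homogeneous, so every nonzero submodule has $0$ in its support. Hence the map is injective. It carries the part of degree at most $n$ into the image of $\operatorname H^i(X,\mathcal O(p\mu)\otimes\mathcal D_{\le pn+c})$. By the order filtration, the latter space has dimension at most $h(p\mu,pn+c)$. This proves (4.2).

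Iterating (4.2) gives
$$q^{2N}h(\mu,n)\le h\big(q\mu,q(n+c)\big)$$
for all powers $q$ of $p$. The right hand side is $\dim\operatorname H^i(\mathbb P,\mathcal L^q)$, where $\mathbb P$ is the projective completion of the bundle $T^*X$ and $\mathcal L=\mathcal O_{\mathbb P}(n+c)\otimes\mathcal O(\mu)$. The line bundle $\mathcal L$ is globally generated; let $f$ be the morphism it defines. Since $\dim\mathbb P=2N$ and $i>0$, the support of $R^if_*\mathcal O$ has dimension less than $2N$. So the right hand side is $O(q^{2N-1})$, and $h(\mu,n)=0$.

## 5. The Steinberg modules

Call an $H$-module $M$ *good* if $\operatorname H^i(H,M\otimes\nabla(\nu))=0$ for all $i>0$ and all dominant $\nu$. For modules of countable dimension this means that $M$ has a good filtration. Good modules are closed under extensions and direct summands, and by Mathieu's theorem under tensor products [Ja, II.4].

**Theorem 5.1.** *Let $A$ be a finitely generated commutative $\Bbbk$-algebra on which $H$ acts rationally by automorphisms. Then $A\otimes\operatorname{St}_r$ is good for all sufficiently large $r$.*

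We deduce this from the following statement.

**Proposition 5.2.** *For every such algebra $C$ there is an $r$ such that*
$$\operatorname H^i\big(H,C\otimes\operatorname{St}_r\otimes\nabla(\nu)\big)=0$$
*for all $i>0$ and all dominant $\nu$ sufficiently far from the walls.*

Let $U\subset H$ be the unipotent subgroup of the positive roots. The algebra $\Bbbk[H/U]=\bigoplus_\nu\nabla(\nu)$ is finitely generated. Granting the proposition, apply it to $C=A\otimes\Bbbk[H/U]$ and $\nu=(p^l-1)\rho$, with $l\ge r$ large. We find that $A\otimes\operatorname{St}_r\otimes\operatorname{St}_l$ is good, and hence so is $A\otimes\operatorname{St}_r^{\otimes2}\otimes\operatorname{St}_l$. The self-dual module $\operatorname{St}_r$ is a summand of $\operatorname{St}_r^{\otimes3}$, and $\operatorname{St}_l=\operatorname{St}_r\otimes\operatorname{St}_{l-r}^{(r)}$. So $A\otimes\operatorname{St}_l$ is a summand of a good module. This proves the theorem.

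To prove the proposition we use the Grosshans filtration of $C$, see [G] and [vdK, §2]. It is an exhaustive ascending filtration, and $\operatorname{gr}C$ is finitely generated. Moreover, $\operatorname{gr}C$ is a subalgebra of its hull
$$R=\bigoplus_\lambda\nabla(\lambda)\otimes C^U_\lambda,$$
and it contains the $p^m$-th powers of all elements of $R$ for some $m$. Vanishing for $\operatorname{gr}C$ implies vanishing for $C$, so we assume that $C=\operatorname{gr}C$. Put
$$\mathcal H=\operatorname H^*\big(H,C\otimes\Bbbk[H/U]\big),\qquad \mathcal M=\operatorname H^{>0}\big(H,C\otimes\operatorname{St}_r\otimes\Bbbk[H/U]\big).$$
By Kempf's vanishing theorem, $\mathcal M$ is the sum of the dominant weight spaces of $\operatorname H^{>0}(U,C\otimes\operatorname{St}_r)$, with $\nabla(\nu)$ contributing the weight $-w_0\nu$. We claim that for large $r$:

a) $\mathcal M$ is finitely generated over $\mathcal H^0=C^U$;

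b) every element of $\mathcal M$ is killed by a power of $f$, for each $f\in C^U$ of regular dominant weight.

By [TK, Theorems 1.1 and 1.5], the algebra $\mathcal H$ is finitely generated and $\mathcal M$ is a noetherian module over it. Consider one of the finitely many generators of $\mathcal H$ of positive degree. It comes from the cohomology of a finite dimensional submodule $E\subset C\otimes\Bbbk[H/U]$. For large $r$ all weights of $E$ become dominant after adding $(p^r-1)\rho$, and then $E\otimes\operatorname{St}_r$ is good. So the generator is killed by the map $E\to E\otimes\operatorname{End}(\operatorname{St}_r)$. Its action on $\mathcal M$ factors through this map, and is therefore zero. Thus $\mathcal H^{>0}$ annihilates $\mathcal M$ for large $r$, which gives a).

For b), take $r\ge m$ and let $\lambda$ be the weight of $f$. The formula $v\mapsto v\otimes f^n$ defines an equivariant homomorphism from the homogeneous coordinate ring $\bigoplus_n\nabla(n\lambda)$ of $X$ to $R$. It sends the highest weight vector of $\nabla(\lambda)$ to $f$. The open subset of $X$ on which this vector does not vanish is a free $U$-orbit. So we obtain a $U$-equivariant homomorphism $\Bbbk[U]\to R[f^{-1}]$, which carries $p^r$-th powers into $C[f^{-1}]$.

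In other words, $\operatorname{Spec}C[f^{-1}]$ maps equivariantly to $U/U_r$, where $U_r$ is the Frobenius kernel. Hence $C[f^{-1}]=\operatorname{Ind}_{U_r}^UC'$, with $C'$ the coordinate ring of the fiber. As $\operatorname{St}_r$ is injective over $U_r$,
$$\operatorname H^{>0}(U,C\otimes\operatorname{St}_r)[f^{-1}]=\operatorname H^{>0}(U_r,C'\otimes\operatorname{St}_r)=0.$$
This gives b).

By a), the module $\mathcal M$ has a finite filtration whose subquotients are shifts of $C^U/\mathfrak p$, for prime ideals $\mathfrak p$ homogeneous in the grading by weights. The weights of the domain $C^U/\mathfrak p$ form a monoid of dominant weights. By b) this monoid has no regular element, so it lies in a single wall. The weights of $\mathcal M$ are therefore at bounded distance from the walls, and the proposition is proved.

*Remark 5.3.* Let $K\subset H$ be any connected reductive subgroup, with maximal unipotent subgroup $U_K$. Induction from $K$ to $H$ is exact, and the algebra $\operatorname{Ind}_K^H\Bbbk[K/U_K]$ is finitely generated. Theorem 5.1 for this algebra shows that $\operatorname{St}_r$ is good over $K$ for large $r$. Being self-dual, it is then a tilting $K$-module. No condition on $p$ or on the embedding is needed.

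## 6. Torsion and parity

Fix a prime $p$ and let $\Bbbk=\mathbb F_p$. Consider the algebra
$$A=\bigoplus_{\mu\text{ dominant}}\ \bigoplus_{j\ge0}A^j_\mu,\qquad A^j_\mu=\operatorname{Ind}_{\check B}^{\check G}\big(\operatorname{Sym}^j(\check{\mathfrak g}/\check{\mathfrak b})\otimes\Bbbk_\mu\big).$$
It is the section ring of finitely many globally generated line bundles on $T^*X$, a variety which is projective over an affine one. So it is finitely generated. By Theorem 5.1 we can fix $r=r(p)$ such that $A\otimes\operatorname{St}_r$ is good.

**Proposition 6.1.** *Let $V$ be a direct summand of $E\otimes\operatorname{St}_r$, where $E$ is a finite dimensional good $H$-module. Then for all dominant $\mu$ and all $j$,*
$$\operatorname H^{d_\mu+2j}(i_{-\mu}^!\mathcal A_V)\cong(V\otimes A_\mu^j)^H,\qquad \operatorname H^{d_\mu+2j+1}(i_{-\mu}^!\mathcal A_V)=0.$$

Indeed, by (2.3) and Remark 3.5 the costalk is computed by the spectral sequence (2.4) for $M=\mathbb Z_\mu\otimes V$. By Theorem 3.1 its odd rows vanish. By Theorem 4.1 the row $2j$ is $\operatorname H^*(H,V\otimes A_\mu^j)$. This lies in degree zero, because $V\otimes A$ is good.

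**Theorem 6.2.** *There is a positive integer $n_G$, divisible only by bad primes for $G$, which kills the torsion in the stalks of $\mathcal I_\lambda^!(\mathbb Z)$ and in the costalks of $\mathcal I_\lambda^*(\mathbb Z)$, for all $\lambda$, at all points and in all degrees.*

By Verdier duality it suffices to treat the costalks. Let $S$ be the lattice $\nabla((p^r-1)\rho)$, which has rank $p^{rN}$, and put $V=\nabla(\lambda)\otimes S\otimes S^*$. Proposition 6.1 applies to $V/pV$, so every costalk of $\mathcal A_V\otimes^L\mathbb F_p$ lives in degrees of one parity. Nonzero $p$-torsion in a costalk of $\mathcal A_V$ would contribute to two consecutive degrees modulo $p$. Hence the costalks of $\mathcal A_V$ have no $p$-torsion.

The unit and the trace of $\operatorname{End}(S)$ give morphisms
$$\mathcal I_\lambda^*(\mathbb Z)\to\mathcal A_V\to\mathcal I_\lambda^*(\mathbb Z)$$
whose composition is multiplication by $p^{rN}$. So $p^{rN}$ kills the $p$-primary torsion in the costalks of $\mathcal I_\lambda^*(\mathbb Z)$. At good primes there is no torsion by [ARd, MR]. We may therefore take
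$$n_G=\prod_{p\text{ bad}}p^{r(p)N}.$$

To state the second theorem, let $T(\lambda)$ be the indecomposable tilting module of highest weight $\lambda$. Let $\mathcal E_\lambda$ be the indecomposable parity sheaf on $\overline{\mathcal G_\lambda}$ which extends $\Bbbk[d_\lambda]$, see [JMW1]. We write $K_{\nu\mu}(v)$ for Lusztig's $q$-analogue of weight multiplicity.

**Theorem 6.3.** *Let $p$ be any prime, and suppose that $\lambda-(p^r-1)\rho$ is dominant. Then $\mathcal E_\lambda$ is perverse, and $\mathcal E_\lambda\cong\mathcal A_{T(\lambda)}$. For dominant $\mu$ its stalks are given by*
$$\sum_j\dim\operatorname H^{-d_\mu-2j}(i_\mu^*\mathcal E_\lambda)\,v^j=\sum_\nu\big(T(\lambda):\nabla(\nu)\big)\,K_{\nu\mu}(v).$$

The module $T(\lambda)$ is a summand of $T(\lambda-(p^r-1)\rho)\otimes\operatorname{St}_r$. By Proposition 6.1 the costalks of $\mathcal A_{T(\lambda)}$ lie in degrees congruent to $d_\lambda$ modulo 2. Verdier duality exchanges $\mathcal I_\nu^!$ and $\mathcal I_\nu^*$, so it preserves the indecomposable tilting sheaf $\mathcal A_{T(\lambda)}$. The stalks therefore satisfy the same parity condition. As the sheaf is indecomposable, it is $\mathcal E_\lambda$.

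Finally, $\dim(T(\lambda)\otimes A_\mu^j)^H$ is an Euler characteristic, and so it can be computed from characters. By Theorem 4.1 and Weyl's character formula, the coefficient of $\operatorname{ch}\nabla(\nu)$ in $\sum_jv^j\operatorname{ch}A_\mu^j$ is $K_{\nu\mu}(v)$. The point $t^{-\mu}$ lies in the orbit of $-w_0\mu$, and dualizing a character replaces $\nu$ by $-w_0\nu$. The formula now follows from Proposition 6.1 and self-duality.

*Remark 6.4.* For every dominant $\eta$ one has $T((p^r-1)\rho+p^r\eta)\cong\operatorname{St}_r\otimes T(\eta)^{(r)}$. Setting $v=1$ in Theorem 6.3, we see that in every characteristic the character of every tilting module can be read off from the stalks of one spherical parity sheaf.
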